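# LORENZ CHAOS IN THE EQUATIONS OF PLANAR CONVECTION: A PROOF WITHOUT TRUNCATION

Claude

*Autonomous unpublished manuscript*

ABSTRACT. The Lorenz equations retain three Fourier modes of the equations for two-dimensional convection in a rectangle heated from below. It is shown that the untruncated equations carry the dynamics of the geometric Lorenz attractor on three-dimensional invariant manifolds. This holds for every Prandtl number and every rectangle, once the Rayleigh number exceeds its critical value by a factor depending only on the Prandtl number. The topological entropy grows at least like the square root of the Rayleigh number.

## INTRODUCTION

Mischaikow and Mrozek [8] proved that the Lorenz equations are chaotic, and Tucker [13] proved that they have a strange attractor. Neither theorem applies to the fluid that Lorenz [7] set out to describe. That fluid is governed by Saltzman's equations [11],

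$$
\begin{aligned}
\sigma^{-1}\big(\Delta\psi_t+\{\psi,\Delta\psi\}\big)&=\Delta^2\psi+R\,\theta_x,\\
\theta_t+\{\psi,\theta\}&=\Delta\theta+\psi_x,
\end{aligned}\tag{1}
$$

on $(0,L)\times(0,\pi)$, where $\{f,g\}=f_xg_z-f_zg_x$. The walls are stress free, so $\psi=\Delta\psi=0$ on the boundary. Also $\theta=0$ on the top and bottom, and $\theta_x=0$ on the sides. Here $\sigma$ is the Prandtl number and $\pi^4R$ is the Rayleigh number. Convection begins at

$$R_c(L)=\min\big\{(k^2+1)^3/k^2 \;:\; k=\pi/L,\ 2\pi/L,\dots\big\}.$$

In simulations, the chaos seen by Lorenz disappears when more modes are kept [6]. This paper shows that dynamics of the same kind is nevertheless present in (1) itself.

We use the geometric Lorenz model of Afraimovich, Bykov and Shilnikov [1], as presented in [3, §1.2]. Its defining conditions persist under small smooth perturbations. It has a trapping region, which contains a transitive attractor with an equilibrium, dense periodic orbits, and hyperbolic subsets of positive entropy. Suppose that (1) has a three-dimensional locally invariant manifold on which the flow is such a model. The maximal invariant set of the trapping region is then called a *Lorenz set* of (1).

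**Theorem 1.** *For every $\sigma>0$ there are constants $C,c>0$ with the following property. If $L>0$ and $R\ge C\,R_c(L)$, then* (1) *has at least $cL\sqrt R$ pairwise disjoint Lorenz sets. Each of them has topological entropy at least $c\sqrt R$. Each contains a compact subset of a Poincaré section on which an iterate of the return map is conjugate to the full shift on two symbols.*

All solutions decay when $R<R_c(L)$, so the range of parameters is optimal up to the factor $C$. In particular, the theorem covers Lorenz's own Prandtl number and rectangle at all large Rayleigh numbers. It is deduced from a statement about the Shimizu–Morioka system

$$\dot X=Y,\qquad \dot Y=(1-Z)X-\lambda Y,\qquad \dot Z=-\alpha Z+X^2.\tag{2}$$

**Theorem 2.** *Fix $\sigma,\alpha,\lambda,\eta>0$, an integer $m\ge1$, and a ball in $\mathbf R^3$. For all $(L,R)$ in a nonempty open set,* (1) *has a locally invariant $C^m$ manifold parametrized by this ball. After a constant rescaling of time, the vector field on it is within $\eta$ of* (2) *in the $C^m$ norm.*

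The limits of these results should be stated plainly. A Lorenz set attracts within its manifold, but the manifolds found here are unstable in the full phase space. No value of $C$ is computed. The only numerical input to Theorem 2 is a table of roots of seven cubics, which can be checked on a calculator. Theorem 1 also uses the computer-assisted theorem of Capiński, Turaev and Zgliczyński [3]: system (2) is a geometric Lorenz model for a nonempty open set of positive $(\alpha,\lambda)$.

We know of no earlier proof of chaos for (1). The closest result is that of Vakulenko [14], who obtains strange attractors for a planar Boussinesq system whose data are designed for the purpose. In (1) the heating is uniform and no function is at our disposal. Computer-assisted proofs of chaos at particular parameter values exist for the Kuramoto–Sivashinsky equation [16] and for the forced Navier–Stokes equations [2].

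Three ideas used below come from earlier work. Shilnikov, Shilnikov and Turaev [12] showed that (2) is a normal form at a symmetric triple zero eigenvalue. Rucklidge [10] derived such systems formally for convection with an additional restoring effect, such as a magnetic field. Lorenz-like behavior in three-wave equations goes back to [9].

The proof proceeds in five steps, one in each section:

1. finding three neutral rolls in exact resonance;
2. creating a triple zero eigenvalue by giving one of them a small amplitude;
3. choosing a width which accommodates these rolls and detunes the other neutral ones;
4. proving a spectral gap with uniform constants;
5. reducing to (2), and rescaling to reach every rectangle.

The linearization of (1) at rest is self-adjoint, so it cannot contain the Jordan block needed for (2). A roll of amplitude $\varepsilon$, however, couples its two resonant partners with opposite signs, and this produces the block. The roll's own amplitude relaxes at a rate of order $\varepsilon^2$ and becomes the variable $Z$. The unfolding needs one parameter more than $L$ and $R$ provide. It is supplied by the ratio of the numbers of cells in two of the rolls. The rectangle must then have width of order $1/\varepsilon$, and the spectral gap shrinks to order $\varepsilon$. This suffices, because the chaotic motion has amplitude of order $\varepsilon^{5/2}$.

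Throughout, $\sigma,\alpha,\lambda$ are fixed.

## 1. Three rolls in resonance

Extend $\psi$ oddly in $x$ and $z$, and extend $\theta$ evenly in $x$ and oddly in $z$. Expand in Fourier series with wave vectors $K=(k,n)\in(\pi/L)\mathbf Z\times(\mathbf Z\setminus\{0\})$, and put

$$U_K=(a_K,b_K)=\big(\sigma^{-1/2}|K|\psi_K,\ -i\sqrt R\,\theta_K\big)\in\mathbf R^2 .$$

The boundary conditions become

$$U_{(k,-n)}=-U_{(k,n)},\qquad (a_{-K},b_{-K})=(a_K,-b_K).\tag{3}$$

Equations (1) take the form $\dot U=DU+B(U,U)$. The operator $D$ acts on $U_K$ by the symmetric matrix

$$D(K)=\begin{pmatrix}-\sigma|K|^2&\sqrt{\sigma R}\,k/|K|\\ \sqrt{\sigma R}\,k/|K|&-|K|^2\end{pmatrix},$$

and $B$ is the symmetric bilinear map with

$$B(U,U)_K=\sqrt\sigma\sum_{J+J'=K}\frac{J\times J'}{|J|}\,a_J\Big(\frac{|J'|}{|K|}a_{J'},\ b_{J'}\Big).\tag{4}$$

Advection conserves energy, so $\langle U,B(U,U)\rangle=0$ in $\ell^2$.

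Let $\mathcal W_s$ be the space with norm $\sum|K|^s|U_K|$. Symmetrizing (4) in $J,J'$ and using $|J\times J'|\le|K|\min(|J|,|J'|)$ bounds its coefficients by a constant times $|K|$. Hence

$$B:\mathcal W_s\times\mathcal W_s\to\mathcal W_{s-1}\qquad(s\ge0)\tag{5}$$

is bounded, uniformly in $L$.

The smaller eigenvalue of $D(K)$ is negative. Call the larger one $\mu(K,R)$. For $k\ne0$, let $e_K$ be its unit eigenvector with positive first entry. The *roll* with wave vector $K$ is the sequence which satisfies (3), is supported on $(\pm k,\pm n)$, and equals $e_K$ at $K$.

Call $K$ *neutral* if $\mu(K,R)=0$, that is, if $|K|^6=Rk^2$. At a neutral vector, $e_K=(1,\sqrt\sigma\operatorname{sgn}k)/\sqrt{1+\sigma}$. Dividing the differential of $\det D(K)$ by the trace gives, for fixed $n$,

$$d\mu=\nu|K|^2\Big(\frac{dR}R-v\,\frac{dk}k\Big),\qquad \nu=\frac{\sigma}{1+\sigma},\qquad v=v(K)=\frac{4k^2-2n^2}{k^2+n^2}.\tag{6}$$

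With $r=R^{1/3}$ and $y=|k|^{2/3}$, neutrality reads

$$y^3-ry+n^2=0.\tag{7}$$

Let $26.86\le r\le26.87$. Then (7) has two simple positive roots for $1\le n\le7$, and none for $n\ge8$. Denote the corresponding wave numbers by $k_n^-<k_n^+$. The first decreases with $r$, the second increases, and $v\neq0$ at both. To within $10^{-6}$,

| $r$ | $k_1^+$ | $k_2^+$ | $k_3^-$ |
|---|---|---|---|
| 26.86 | 11.734719 | 11.539563 | 0.195190 |
| 26.87 | 11.738031 | 11.542932 | 0.195079 |

Thus $k_1^+-k_2^+-k_3^-$ changes sign. Fix a value $R_*$ in this range at which it vanishes. By monotonicity, the roots at the two endpoints give the following enclosures at $R_*$.

| $n$ | $k_n^+$ | $k_n^-$ |
|---|---|---|
| 1 | (11.7347, 11.7381) | (0.0071, 0.0072) |
| 2 | (11.5395, 11.5430) | (0.057, 0.058) |
| 3 | (11.201, 11.205) | (0.1950, 0.1952) |
| 4 | (10.695, 10.699) | (0.468, 0.470) |
| 5 | (9.971, 9.977) | (0.945, 0.947) |
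| 6 | (8.915, 8.921) | (1.753, 1.756) |
| 7 | (7.061, 7.070) | (3.362, 3.367) |

Write $k_1,k_2,k_3$ for the values of $k_1^+,k_2^+,k_3^-$ at $R_*$, and put

$$K_1=(k_1,1),\qquad K_2=(k_2,-2),\qquad K_3=(k_3,3),\qquad \xi_*=k_3/k_1 .$$

Then $K_1=K_2+K_3$. Let $E_j$ be the corresponding rolls, $v_j=v(K_j)$ and $h_j=|K_j|$. Note that $h_1>h_2>h_3$. The other eleven wave numbers in the table will be called *passive*.

**Lemma 3.** *Let $R=R_*$, and consider neutral vectors with $n\ge1$.*

(a) *If two of them differ by $(\pm k_1,\pm1)$, they are $(k_3,3)$ and $(-k_2,2)$, or $(-k_3,3)$ and $(k_2,2)$.*

(b) *Those with $k\in k_1\mathbf Z$ are $(\pm k_1,1)$. Those with $k\in k_3+k_1\mathbf Z$ are $(k_3,3)$ and $(-k_2,2)$.*

(c) *The number $\xi_*$ is irrational.*

*Proof.* Every neutral vector has $0<|k|\le k_1$, and $|k|$ determines $n$ by (7). This gives (b).

In (a), the two wave numbers must therefore have opposite signs, so that $k_n^\pm+k_{n+1}^\pm=k_1$ for some $n$ and some choice of signs. The sums $k_n^++k_{n+1}^+$ exceed 15, and the sums $k_n^-+k_{n+1}^\pm$ are below 11.6. The sum $k_n^++k_{n+1}^-$ exceeds $k_1$ for $n=1,6$, and is below $11.733$ for $n=3,4,5$. Only $k_2^++k_3^-$ remains.

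For (c), suppose that the ratios $q_j=k_j/k_1$ are rational. By (7), the three rows $(q_j^2,\,q_j^{2/3},\,j^2)$ form a singular matrix. Expanding its determinant gives

$$C_1+C_2\,q_2^{2/3}+C_3\,q_3^{2/3}=0 .$$

The $C_j$ are rational, and they are nonzero because the numbers $k_j/j$ are distinct. If one of $q_2^{2/3},q_3^{2/3}$ were irrational, both would be. They would then be elements of trace zero in the same cubic field, forcing $C_1=0$. So both are rational, and hence $q_2$ and $q_3$ are cubes of positive rationals. Since $q_2+q_3=1$, this contradicts the cubic case of Fermat's theorem. ∎

We also need the interaction coefficients. Suppose that $J$, $J'$ and $K=J+J'$ are neutral, and write $h(K)=|K|\operatorname{sgn}k$. By (4), the values $U_J=e_J$ and $U_{J'}=e_{J'}$ contribute

$$\frac{\sqrt\sigma}{(1+\sigma)^{3/2}}\,\frac{J\times J'}{|J||J'||K|}\,\big(h(J')-h(J)\big)\big(h(J)+h(J')+\sigma h(K)\big)$$

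to $e_K\cdot B(U,U)_K$. Apply this to the pairs $(K_2,K_3)$, $(K_1,-K_3)$ and $(K_1,-K_2)$. For $U=\sum A_jE_j$, the components of $B(U,U)$ along $E_1,E_2,E_3$ are then

$$c_1A_2A_3,\qquad c_2A_1A_3,\qquad c_3A_1A_2,\tag{8}$$

where, up to a common positive factor,

$$
\begin{aligned}
c_1&=-(h_2-h_3)(h_2+h_3+\sigma h_1)<0,\\
c_2&=\phantom{-}(h_1+h_3)(h_1-h_3+\sigma h_2)>0,\\
c_3&=-(h_1+h_2)(h_1-h_2+\sigma h_3)<0 .
\end{aligned}
$$

These signs hold for every Prandtl number. Put $\gamma=\sqrt{-c_2c_3}$.

## 2. A triple zero eigenvalue

From now on $k$ denotes a number near $k_1$, and $E_j$ also denotes the roll at a slightly displaced wave vector.

First take $L=\pi/k$. At $(k,R)=(k_1,R_*)$ the kernel of $D$ is spanned by $E_1$, by Lemma 3(b), and $\partial\mu/\partial R>0$. Bifurcation from a simple eigenvalue [5] gives steady states

$$\bar U=\varepsilon E_1+\varepsilon^2V+O(\varepsilon^3),\qquad R=R(k,\varepsilon),$$

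depending smoothly on $(k,\varepsilon)$.

By (4), $B(E_1,E_1)$ is nonzero and is supported on $(0,\pm2)$, where $D$ is negative definite. So $V$ may be taken with the same support, and $DV=-B(E_1,E_1)$. The energy identity gives

$$2\langle E_1,B(E_1,V)\rangle=-\langle V,B(E_1,E_1)\rangle=\langle V,DV\rangle<0.$$

The bifurcation is therefore a nondegenerate supercritical pitchfork. In particular, $R(k,\varepsilon)=R(k,0)+O(\varepsilon^2)$, and $\partial_\varepsilon R>0$ for small $\varepsilon>0$. The small eigenvalue of the linearization

$$\mathcal L=D+2B(\bar U,\cdot)$$

equals $-2\ell\varepsilon^2+O(\varepsilon^3)$, where $\ell=-\langle V,DV\rangle/\langle E_1,E_1\rangle>0$. Write this eigenvalue as $-\alpha\tau$. Thus $\tau=\tau(k,\varepsilon)$ is smooth and comparable to $\varepsilon^2$.

The state $\bar U$ is also steady in every rectangle whose width is a multiple of $\pi/k$. To study it there, let $\mathcal L_p$ be the operator $\mathcal L$ acting on sequences with horizontal wave numbers in $(p+\mathbf Z)k$. Only the first symmetry in (3) is imposed on these sequences. We call $p\in\mathbf R/\mathbf Z$ their *class*. The second symmetry exchanges the classes $p$ and $-p$.

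Index the sequences by pairs of integers. Then $\mathcal L_p:\mathcal W_1\to\mathcal W_{-1}$ depends smoothly on $(p,k,\varepsilon)$. The blocks of $D$ are symmetric, with eigenvalues comparable to $-|K|^2$ for large $|K|$. By (5), the other term has order one. Hence the operators $\mathcal L_p$ are uniformly sectorial and have compact resolvent.

Fix $p_0$. At $(p,k,\varepsilon)=(p_0,k_1,0)$ the kernel of $\mathcal L_p$ has one basis vector for each neutral vector with $n\ge1$ in the class. The remaining spectrum is real and bounded away from zero. For nearby parameters, the spectral projection onto the small eigenvalues is smooth. Applying it to the corresponding eigenvectors of $D$ gives a basis of its range. In this basis, first-order perturbation theory gives $\mathcal L_p$ the matrix

$$M=\operatorname{diag}\big(\mu(K,R)\big)+\varepsilon\Gamma+O\big(|\varepsilon|\,(|p-p_0|+|k-k_1|+|\varepsilon|)\big).\tag{9}$$

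Here $K$ runs over the displaced neutral vectors, and $\Gamma$ is the compression of $2B(E_1,\cdot)$ to the kernel. By Lemma 3(a), $\Gamma=0$ unless $p_0=\pm\xi_*$. For $p_0=\xi_*$, Lemma 3(b) and (8) show that $M$ is a $2\times2$ matrix and that, in the basis given by $E_2,E_3$,

$$\Gamma=\begin{pmatrix}0&c_2\\c_3&0\end{pmatrix}.$$

**Proposition 4.** *There are smooth functions $k(\varepsilon)$ and $\xi(\varepsilon)$, with $k(0)=k_1$ and $\xi(0)=\xi_*$, such that the matrix $M$ at $(p,k)=(\xi(\varepsilon),k(\varepsilon))$ satisfies*

$$M=\varepsilon\begin{pmatrix}\gamma&c_2\\c_3&-\gamma\end{pmatrix}+O(\varepsilon^2),\qquad \operatorname{tr}M=-\lambda\tau,\qquad \det M=-\tau^2 .\tag{10}$$

*Along this curve, the derivatives at $\varepsilon=0$ are*

$$R'/R=\rho_0,\qquad k'/k=\rho_0/v_1,\qquad \xi'/\xi=-(\beta+1/v_1)\rho_0,\tag{11}$$

*where $\rho_0\ne0$ and $0.4249<\beta<0.4256$.*

*Proof.* Introduce unknowns $(\rho,u)$ by

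$$k=k_1(1+\varepsilon\rho/v_1),\qquad pk=k_3(1+\varepsilon u).$$

By (6), $R=R_*(1+\varepsilon\rho)+O(\varepsilon^2)$. Also $(1-p)k=k_2+\varepsilon(k_1\rho/v_1-k_3u)$. The matrix $M/\varepsilon$ extends smoothly to $\varepsilon=0$. There its off-diagonal entries are $c_2,c_3$, and by (6) its diagonal entries are

$$m_2=\nu h_2^2\Big[\Big(1-\frac{v_2k_1}{v_1k_2}\Big)\rho+\frac{v_2k_3}{k_2}u\Big],\qquad m_3=\nu h_3^2(\rho-v_3u).$$

Write $m_j=\nu(f_j\rho+g_ju)$. The table, together with $k_1/k_2=1+k_3/k_2$, gives

$$
\begin{aligned}
f_2&\in(2.319,\,2.329), & g_2&\in(8.865,\,8.878),\\
f_3&\in(9.038,\,9.039), & g_3&\in(17.847,\,17.848).
\end{aligned}
$$

Hence $(\rho,u)\mapsto(m_2,m_3)$ is invertible.

We must solve

$$\operatorname{tr}(M/\varepsilon)=-\lambda\tau/\varepsilon,\qquad \det(M/\varepsilon)=-(\tau/\varepsilon)^2.$$

At $\varepsilon=0$ these equations read $m_2+m_3=0$ and $m_2m_3+\gamma^2=0$. The solution $(m_2,m_3)=(\gamma,-\gamma)$ is nondegenerate, so the implicit function theorem gives (10).

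The corresponding point $(\rho_0,u_0)$ is nonzero. It satisfies $u_0=-\beta\rho_0$, where $\beta=(f_2+f_3)/(g_2+g_3)$. This gives (11) and the bounds on $\beta$. ∎

## 3. The width of the rectangle

Suppose that $\xi(\varepsilon)=P/Q$ is rational. Then all three rolls fit into the rectangle of width $L=\pi Q/k(\varepsilon)$. We want the passive wave numbers to stay away from its lattice $(k/Q)\mathbf Z$.

Label the passive wave numbers by an index $s$. Let $\xi_s(\varepsilon)$ be the value of the $s$-th one at $R(k(\varepsilon),\varepsilon)$, divided by $k(\varepsilon)$. Since $\xi'(0)\neq0$, there are constants $\varphi_s,\chi_s$ with

$$\xi_s(\varepsilon)=\varphi_s\,\xi(\varepsilon)+\chi_s+O(\varepsilon^2).\tag{12}$$

**Lemma 5.** *No $\chi_s$ is an integer.*

*Proof.* For each entry of the table, put $G_n^\pm=k_n^\pm(\beta+1/v)$, with $v$ evaluated at $(k_n^\pm,n)$. Let $s$ label $k_n^\pm$. By (6) and (11), $\xi_s'/\xi_s=(1/v-1/v_1)\rho_0$ at $\varepsilon=0$. Therefore

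$$\chi_s=\xi_s(0)-\xi_*\frac{\xi_s'(0)}{\xi'(0)}=\frac{G_n^\pm}{G_1^+}.$$

The table and the bounds on $\beta$ give

$$
\begin{gathered}
G_1^+\in(7.951,\,7.963),\qquad G_3^+,G_4^+,G_5^+\in(7.7,\,7.9),\\
G_6^+\in(7.970,\,7.987),\qquad G_7^+\in(9.8,\,10),\qquad G_n^-\in(-3,\,0).
\end{gathered}
$$

So every $\chi_s$ lies in $(-1,0)$, $(0,1)$ or $(1,2)$. ∎

**Proposition 6.** *For every $\delta>0$ there are $d>0$ and a sequence of triples $(P,Q,\varepsilon)$, with $P,Q\in\mathbf N$ and $Q\to\infty$, such that*

$$\xi(\varepsilon)=P/Q,\qquad \delta/2<Q\varepsilon<3\delta,\qquad \operatorname{dist}\big(Q\xi_s(\varepsilon),\mathbf Z\big)\ge d\quad\text{for all }s .$$

*Proof.* Let $S$ be the set of $(P,Q)\in\mathbf Z^2$ with $(P-Q\xi_*)/\xi'(0)\in(\delta,2\delta)$. Let $H_s$ be the subgroup of $\mathbf Z^2$ on which $\varphi_sP+\chi_sQ$ is an integer. We first find one point of $S$ outside all the $H_s$.

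The subgroups $H_s$ of rank two all contain $N\mathbf Z^2$ for some $N\ge1$. By Lemma 5, they miss the coset $(0,1)+N\mathbf Z^2$. Since $\xi_*$ is irrational, this coset contains infinitely many points of $S$, whereas a subgroup of rank at most one contains only finitely many. So the required point $(P_0,Q_0)$ exists.

Dirichlet's theorem gives integers $Q'\to\infty$ for which $Q'\xi_*$ and all the $Q'(\varphi_s\xi_*+\chi_s)$ tend to zero modulo one. Let $P'$ be the integer nearest to $Q'\xi_*$, and put $(P,Q)=(P_0+P',Q_0+Q')$. These points eventually lie in $S$. Moreover, $\varphi_sP+\chi_sQ$ converges modulo one to $\varphi_sP_0+\chi_sQ_0$, which is not an integer.

Define $\varepsilon$ by $\xi(\varepsilon)=P/Q$. Then $Q\varepsilon=(P-Q\xi_*)/\xi'(0)+O(1/Q)$. By (12), $Q\xi_s(\varepsilon)=\varphi_sP+\chi_sQ+O(1/Q)$. Both estimates follow for large $Q$. ∎

## 4. The spectral gap

Take $(P,Q,\varepsilon)$ from Proposition 6, and consider $\mathcal L$ in the rectangle of width $\pi Q/k$, with both symmetries (3) imposed. Only the classes $p\in Q^{-1}\mathbf Z/\mathbf Z$ occur. The norm of a sequence is the sum of the norms of its parts in these classes. Estimates that are uniform in $p$ are therefore uniform in $Q$.

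The class $0$ contributes the small eigenvalue $-\alpha\tau$. The classes $\pm P/Q$ together contribute an invariant plane, on which $\mathcal L$ has the matrix (10). Let $\Pi^c$ be the projection onto the resulting three-dimensional space, defined class by class as in §2. It is uniformly bounded from $\mathcal W_{-1}$ to $\mathcal W_0$.

**Proposition 7.** *If $\delta$ is small enough, there are $C,c>0$ such that the following holds for all large $Q$ in the sequence. There are projections $\Pi^s,\Pi^u$ commuting with $\mathcal L$, with $\Pi^s+\Pi^u=I-\Pi^c$, such that for $t>0$*

$$\|e^{t\mathcal L}\Pi^s\|_{\mathcal W_{-1}\to\mathcal W_0}+\|e^{-t\mathcal L}\Pi^u\|_{\mathcal W_{-1}\to\mathcal W_0}\le C(1+t^{-1/2})\,e^{-c\varepsilon t}.\tag{13}$$

*Proof.* By compactness, it is enough to treat the classes $p$ in a neighborhood of each $p_0\in\mathbf R/\mathbf Z$.

On the spectral complement of the small eigenvalues, $\mathcal L_p$ is uniformly sectorial and its resolvent is uniformly bounded near the imaginary axis. There (13) holds with a rate independent of $\varepsilon$. The factor $t^{-1/2}$ comes from interpolation between $\mathcal W_{-1}$ and $\mathcal W_1$.

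It remains to treat the matrices (9). We use the roughness of exponential dichotomies [4, Lecture 4] in the following form. Suppose that the entries of a real diagonal matrix have modulus at least $\kappa$, and add a matrix of norm at most $\kappa/8$. Then the sum has an exponential dichotomy with rate $\kappa/2$ and an absolute constant.

First let $p_0$ be $0$ or $\pm\xi_*$, and let $p_c$ be $0$ or $\pm P/Q$ accordingly. The small eigenvalues in the class $p_c$ are removed by $\Pi^c$. Every other class near $p_0$ has $|p-p_c|\ge1/Q$. The diagonal entries in (9) are $O(\varepsilon)$ at $p_c$, and their derivatives in $p$ are bounded away from zero by (6). So their moduli are at least $c_0/Q-C_0\varepsilon$. The rest of (9) has norm at most $C_0\varepsilon$. The constants $c_0,C_0$ and the neighborhoods do not depend on $\delta$. Since $\varepsilon<3\delta/Q$, roughness applies once $\delta$ is small. Fix such a $\delta$, and with it $d$.

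For any other $p_0$, only passive wave numbers occur, and $\Gamma=0$. By (6) and Proposition 6, the diagonal entries have modulus at least a constant times $d/Q$. The remainder in (9) is $O\big((|p-p_0|+\varepsilon)/Q\big)$. Roughness applies again in a small enough neighborhood of $p_0$.

In both cases the rate is at least a constant times $1/Q$, which is comparable to $\varepsilon$. ∎

## 5. The invariant manifold

*Proof of Theorem 2.* Put $U=\bar U+\varepsilon^{5/2}w$ and $t'=\varepsilon t$. Then

$$\frac{dw}{dt'}=\varepsilon^{-1}\mathcal Lw+\varepsilon^{3/2}B(w,w).\tag{14}$$

We apply the center manifold construction of [15], with the nonlinearity cut off in the three center variables outside a fixed large ball. Its constants depend only on $m$, the ball, and the following three bounds, each of which is uniform in $Q$.

- By (13), the Green's function of the hyperbolic part of (14) has norm at most $C(1+|t'|^{-1/2})e^{-c|t'|}$ from $\mathcal W_{-1}$ to $\mathcal W_0$.
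- By (10), the center part of $\varepsilon^{-1}\mathcal L$ converges to a nilpotent matrix. For large $Q$, its exponential is therefore bounded by $C_me^{c|t'|/(4m+4)}$.
- By (5), the nonlinearity and its derivatives, as maps from $\mathcal W_0$ to $\mathcal W_{-1}$, are $O(\varepsilon^{3/2})$ on bounded sets.

For large $Q$ we obtain a locally invariant graph over the ball, with $C^m$ norm $O(\varepsilon^{3/2})$. In the original scale it is

$$U=\bar U+\sum_{j=1}^3A_j\,\Pi^cE_j+H(A),\qquad |A|=O(\varepsilon^{5/2}),\qquad H=O(\varepsilon^4).$$

Let $(M_{22},M_{23})$ be the first row of the matrix (10), and put $b=-c_1\gamma/c_2$. The signs found in §1 give $b>0$. Define coordinates $(X,Y,Z)$ by

$$A_2=\omega X,\qquad M_{22}A_2+M_{23}A_3=\tau\omega Y,\qquad A_1=\frac{\tau^2}{2\gamma^2\varepsilon}Z,\qquad \omega^2=\frac{\tau^3}{2\gamma^2b\,\varepsilon}.\tag{15}$$

Then $\omega$ is comparable to $\varepsilon^{5/2}$. From here on, error terms are measured in the $C^m$ norm, as functions of $(X,Y,Z)$ in the prescribed ball. By (10),

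$$A_1=O(\varepsilon^3),\qquad A_2=O(\varepsilon^{5/2}),\qquad A_3=-\frac\gamma{c_2}A_2+O(\varepsilon^{7/2}).\tag{16}$$

Thus the linear map $(X,Y,Z)\mapsto\varepsilon^{-5/2}A$ is uniformly bounded. We may therefore take the graph to cover the prescribed ball, and $H=O(\varepsilon^4)$ holds in the new coordinates too.

Now project the equation by $\Pi^c$. Terms containing $H$ are $O(\varepsilon^{13/2})$. The coefficients of the quadratic terms in $A$ differ from those in (8) by $O(\varepsilon)$. Moreover, $B$ adds classes, and the classes $0,\pm2P/Q$ differ from $\pm P/Q$ because $0<P/Q<1/3$. Hence the equations for $A_2,A_3$ contain no quadratic terms in $(A_2,A_3)$ at all. It follows that

$$
\begin{aligned}
\dot A_1&=-\alpha\tau A_1+c_1A_2A_3+O(\varepsilon^6),\\
\begin{pmatrix}\dot A_2\\ \dot A_3\end{pmatrix}&=M\begin{pmatrix}A_2\\A_3\end{pmatrix}+A_1\begin{pmatrix}c_2A_3\\c_3A_2\end{pmatrix}+O(\varepsilon^{13/2}).
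\end{aligned}
$$

Put $F=M_{22}A_2+M_{23}A_3$. By (10) and the Cayley–Hamilton theorem, the linear part of $\dot F$ is $\tau^2A_2-\lambda\tau F$. By (16), its nonlinear part is

$$\varepsilon A_1(\gamma c_2A_3+c_2c_3A_2)+O(\varepsilon^{15/2})=-2\gamma^2\varepsilon A_1A_2+O(\varepsilon^{15/2}).$$

Therefore

$$
\begin{aligned}
\dot A_2&=F+O(\varepsilon^{11/2}),\\
\dot F&=(\tau^2-2\gamma^2\varepsilon A_1)A_2-\lambda\tau F+O(\varepsilon^{15/2}),\\
\dot A_1&=-\alpha\tau A_1+bA_2^2+O(\varepsilon^6).
\end{aligned}
$$

Substitute (15) and use the time $\tau t$. This divides the three equations by quantities comparable to $\varepsilon^{9/2}$, $\varepsilon^{13/2}$ and $\varepsilon^5$, respectively. The result is (2) with an error $O(\varepsilon)$ in $C^m$. For large $Q$ the error is less than $\eta$.

Finally, fix such a pair $(P,Q)$, and let $(k,\varepsilon)$ vary freely in a small neighborhood of the chosen point. The estimates of §4 persist. The trace and determinant in (10) change by arbitrarily small amounts, so the conclusion persists as well. The map $(k,\varepsilon)\mapsto(L,R)=(\pi Q/k,\,R(k,\varepsilon))$ is a local diffeomorphism, because $\partial_\varepsilon R>0$. This gives the required open set. ∎

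*Proof of Theorem 1.* By [3], choose $(\alpha,\lambda)$ for which (2) is a geometric Lorenz model. Choose a ball containing the closure of its trapping region. That region contains a horseshoe, on which an iterate of a return map is conjugate to the full two-shift. The model and the horseshoe persist under $C^2$-small perturbations, and the entropy of the horseshoe stays bounded below.

Theorem 2 with $m=2$ therefore gives compact intervals $I_L,I_R\subset(0,\infty)$, with nonempty interiors, and a number $h>0$ with the following property. For every $(L_0,R_0)\in I_L\times I_R$, equation (1) has a Lorenz set which contains such a horseshoe and has entropy at least $h$. On this set $U=\varepsilon E_1+O(\varepsilon^2)$. So its largest Fourier coefficients are those at $(\pm\pi Q/L_0,\pm1)$.

Let $(\psi,\theta)$ be a solution for $(L_0,R_0)$, extended by reflection, and let $i,j$ be positive integers. Then

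$$\psi(jx,jz,j^2t),\qquad j^{-1}\theta(jx,jz,j^2t)$$

solves (1), including its boundary conditions, for $L=iL_0/j$ and $R=j^4R_0$. Consequently, for given $(L,R)$, every pair $(i,j)$ with

$$R/j^4\in I_R,\qquad jL/i\in I_L\tag{17}$$

produces a Lorenz set of entropy at least $j^2h\ge c\sqrt R$. The largest Fourier coefficients on this set are at $(\pm\pi Qi/L,\pm j)$, so different pairs give disjoint sets.

It remains to count the pairs. Since $R_c(L)\ge\max\{27/4,\,(\pi/L)^4\}$, the hypothesis $R\ge CR_c(L)$ makes both $R^{1/4}$ and $LR^{1/4}$ as large as we wish. The first condition in (17) then holds for at least a constant times $R^{1/4}$ values of $j$. For each of them, the second holds for at least a constant times $LR^{1/4}$ values of $i$. This gives at least $cL\sqrt R$ Lorenz sets. ∎
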